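# Central L-values of level one eigenforms do not vanish

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $L(f,k/2)\ne0$ for every cuspidal Hecke eigenform $f$ of level one and weight $k\equiv0\pmod 4$. More generally, for every newform on $\Gamma_0(3^a)$, and for an explicit positive proportion of its quadratic twists, the central value vanishes only when the root number is $-1$. We also prove Kato's main conjecture at $3$, with $3$ inverted, for all these forms. The main step shows that one Beilinson–Kato class generates the arithmetic cohomology of the whole tower $Y(3^n)$.

## 1. Introduction

Let $f$ be a cuspidal Hecke eigenform of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$. Its root number is $(-1)^{k/2}$, so $L(f,k/2)=0$ when $k\equiv2\pmod4$. It has long been conjectured that there is no other vanishing.

**Theorem A.** *If $4\mid k$, then $L(f,k/2)\neq0$ for every Hecke eigenform $f\in S_k(\mathrm{SL}_2(\mathbb Z))$.*

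The best previous results known to us are the following.

- Conrey and Farmer [CF] deduced the statement from Maeda's conjecture. That conjecture has been checked by computer in a finite range of weights [GM].
- Iwaniec and Sarnak [IS] proved nonvanishing for asymptotically at least half of the forms, on average over $k$. Under GRH, Iwaniec, Luo and Sarnak [ILS] obtained $9/16$.
- For a single large weight, Luo [Lu] obtained a positive proportion, and Balkanova and Frolenkov [BF] the harmonic proportion $1/5$.

See [KLNNX, TB] for recent approaches through Rankin–Cohen brackets.

Theorem A is a case of a more general result. Call a fundamental discriminant $D$ (possibly $1$) **regular** if $\mathbb Q(\sqrt{-3},\sqrt D)$ has class number prime to $3$ and only one prime above $3$. Examples are $1,-3,-4,5,-7,8,12$. Write $\varepsilon(g)$ for the root number of a newform $g$, and $V_g$ for its cohomological Galois representation at a prime above $3$. Write $\operatorname{Sel}$ for the Bloch–Kato Selmer group over $\mathbb Q$.

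**Theorem B.** *Let $f$ be a newform of even weight $k\ge2$, trivial character and level $N=3^a$, $a\ge0$. Let $D$ be regular, and let $g$ be the newform attached to $f\otimes\chi_D$.*

1. *If $\varepsilon(g)=+1$, then $L(g,k/2)\ne0$ and $\operatorname{Sel}(V_g(k/2))=0$.*
2. *If $\varepsilon(g)=-1$, then $\dim\operatorname{Sel}(V_g(k/2))=1$.*

**Theorem C.** *For such $g$, the Iwasawa cohomology group $\mathbf H^2(V_g)$ over $\mathbb Q(\mu_{3^\infty})$ vanishes, and Kato's zeta element generates $\mathbf H^1(V_g)$. In particular, Kato's main conjecture [Ka, Conj. 12.10] holds for $g$ at $p=3$ after inverting $3$.*

The main conjecture is known for many ordinary forms [SU], for many nonordinary forms of weight $k<p$ [CLW], and for CM forms after inverting $p$ [BT]. In Theorem C the weight and the ramification at $3$ are arbitrary, and the residual representation is reducible.

**Corollary D.**

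1. *Let $D$ be regular with $(-1)^\lambda D>0$. Every Hecke eigenform in Kohnen's space $S^+_{\lambda+1/2}(\Gamma_0(4))$ has nonzero $|D|$-th Fourier coefficient. The $D$-th Shimura map to $S_{2\lambda}(\mathrm{SL}_2(\mathbb Z))$ is an isomorphism.*
2. *For every level one cuspidal eigenform $f$, the $D$ with $L(f\otimes\chi_D,k/2)\ne0$ have lower density at least $1/4$ among those giving root number $+1$.*

Kohnen [Ko2] proved a positive proportion for at least one eigenform of each weight $k\ge12$ divisible by $4$.

Our method gives no useful archimedean lower bound for $L(f,k/2)$, so it does not bear on Landau–Siegel zeros. It says nothing about central derivatives.

**Method and credits.** Our starting point was Marcil's proposal [Ma] to allow arbitrary types of $\mathrm{GL}_n(\mathbb Z_p)$, so that no ordinarity condition remains; we use none of his results. We take $n=2$ and treat all types and weights at once, as Colmez–Wang [CW] and Nakamura [Na] do at non-Eisenstein primes.

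At $p=3$ the relevant cohomology is right exact (§2). By Nakayama's lemma, a norm-compatible class generates it as soon as it does so modulo $3$ on $Y(3)$. The usual smoothing factors of Beilinson–Kato elements are not units, so we smooth differently (§3). We then prove generation by computing tame symbols at the four cusps (§4). Evaluation at cusps is also central to Fukaya–Kato [FK]. Kato's reciprocity law gives Theorem C (§5), and a parity argument gives Theorem B (§6). Class number conditions like ours appear in Kriz and Li's work on elliptic curves [KL].

## 2. Right exactness

Replacing $(f,D)$ by $(f\otimes\chi_{-3},-D/3)$ if necessary, we assume in §§2–6 that $3\nmid D$. Put $\chi=\chi_D$. Regularity implies that
$$D=1,\qquad\text{or}\qquad \chi(3)=-1\ \text{ and }\ 3\nmid h(D)h(-3D).$$
Let $\zeta=e^{2\pi i/3}$ and $F=\mathbb Q(\zeta)$. Let $\Sigma$ be the set of primes dividing $3D$. Let $G_\Sigma$ and $G_{F,\Sigma}$ be the Galois groups over $\mathbb Q$ and $F$ of the maximal extension unramified outside $\Sigma\cup\{\infty\}$.

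Let $\mathcal C$ be the category of finite $G_\Sigma$-modules whose composition factors are all $\mathbb F_3$ or $\mu_3$. It is closed under subquotients, extensions and Tate twists. It is also closed under tensoring with $\mathbb Z[\operatorname{Gal}(\mathbb Q(\mu_{3^n})/\mathbb Q)]$.

**Lemma 2.1.**

(a) *For $M\in\mathcal C$ we have $H^2(G_\Sigma,M\otimes\chi)=0$. Hence $M\mapsto H^1(G_\Sigma,M\otimes\chi)$ is right exact on $\mathcal C$.*

(b) *Let $U=H^1(G_{F,\Sigma},\mu_3\otimes\chi)$. If $D=1$, the Kummer classes $[\zeta]$ and $[3]$ are a basis of $U$. If $D\ne1$, then $\dim U=1$.*

*Proof.* Let $R$ be the ring of $\Sigma$-integers of $L=F(\sqrt D)$. Its class number is prime to $3$, so
$$H^1(R,\mu_3)=R^\times/3,\qquad H^2(R,\mu_3)=\operatorname{Br}(R)[3]=\ker\Big(\bigoplus_{w\mid 3D}\mathbb F_3\xrightarrow{\ \mathrm{sum}\ }\mathbb F_3\Big).$$
The group $H^i(G_{F,\Sigma},\mu_3\otimes\chi)$ is the $\chi$-eigenspace of $\operatorname{Gal}(L/F)$ on $H^i(R,\mu_3)$.

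If $D=1$, there is only one $w$, so $H^2=0$. Also $R^\times=\langle-\zeta,\sqrt{-3}\rangle$.

If $D\ne1$, no prime of $F$ above $\Sigma$ splits in $L$. So $\operatorname{Gal}(L/F)$ acts trivially on $H^2$, and its $\chi$-part vanishes. Moreover, the $\Sigma$-unit rank of $L$ exceeds that of $F$ by one, and the two fields have the same $3$-power roots of unity. This proves (b).

By Shapiro's lemma, (a) holds for $M=\mathbb F_3\oplus\mu_3$. The general case follows by dévissage. ∎

Let $Y(M)$ be the curve over $\mathbb Q$ classifying elliptic curves $E$ with a basis $(e_1,e_2)$ of $E[M]$. The curve $Y(3)$ is $\mathbb P^1_F$ minus four $F$-rational cusps, which $\mathrm{SL}_2(\mathbb F_3)$ permutes through $A_4$. Let $\mathrm{St}$ be the space of degree zero $\mathbb F_3$-divisors on these cusps. It is irreducible of dimension $3$, since it is the sum of the three nontrivial characters of the Klein four-group, which $A_4$ permutes transitively. Put
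$$A_n=H^1\big(Y(3^n)_{\overline{\mathbb Q}},\mathbb Z/3^n(2)\big),\qquad \mathcal H_n=H^1(G_\Sigma,A_n\otimes\chi).$$
These carry actions of $\mathrm{GL}_2(\mathbb Z/3^n)$. They form inverse systems under trace and reduction. Let $K_n$ be the $3$-group $\ker(\mathrm{GL}_2(\mathbb Z/3^n)\to\mathrm{GL}_2(\mathbb F_3))$, and let $\mathfrak m_n$ be the maximal ideal of the local ring $\mathbb Z_3[K_n]$.

**Lemma 2.2.** *We have $A_n\in\mathcal C$ and $\mathcal H_n/\mathfrak m_n\mathcal H_n\cong\mathcal H_1$. Residues at the cusps identify $\mathcal H_1$ with $U\otimes\mathrm{St}$.*

*Proof.* Residues give $A_1=\operatorname{Ind}_F^{\mathbb Q}(\mu_3\otimes\mathrm{St})$. This proves the last claim and shows that $A_1\in\mathcal C$.

The module $A_n$ is unramified outside $3$, by good reduction of the modular curve and its cusps. The covering $\pi:Y(3^n)\to Y(3)$ is Galois with group $K_n$. So $\pi_*\mathbb Z/3^n$ is a successive extension of constant sheaves $\mathbb F_3$, and $A_n\in\mathcal C$.

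The trace identifies the quotient of $\pi_*\mathbb Z/3^n$ by $\mathfrak m_n$ with $\mathbb F_3$. Geometric $H^1$ is right exact on an affine curve, so $A_n/\mathfrak m_nA_n=A_1$. Now apply Lemma 2.1(a). ∎

## 3. A norm-compatible class

Put $m=2$ if $D=1$, and $m=|D|$ otherwise. We tensor unit groups with $\mathbb Z_{(3)}$ and usually write them additively.

Let $E$ be an elliptic curve over $Y$, where $Y$ is a smooth $\mathbb Q$-scheme or the spectrum of a field of characteristic zero. For $(c,6)=1$, let ${}_c\theta$ be the function of [Ka, Prop. 1.3]. It has divisor $c^2(0)-E[c]$ and is fixed by the norm maps $[b]_*$ for $(b,c)=1$.

**Lemma 3.1.** *There is a unique family $\theta_A\in\mathcal O(E\smallsetminus E[m])^\times\otimes\mathbb Z_{(3)}$, indexed by $A\in E[m](Y)$, such that*
$$\operatorname{div}\theta_A=(-A)-(0),\qquad [3]_*\theta_A=\theta_{3A}.$$
*It commutes with base change and satisfies $\theta_A(-x)=\theta_{-A}(x)$. For $c\equiv1\pmod{6m}$,*
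$$c^2\theta_A(x)-\theta_A(cx)={}_c\theta(x+A)-{}_c\theta(x).\tag{3.1}$$

*Proof.* Choose a power $Q>1$ of $3$ with $Q\equiv1\pmod m$. The map $[Q]_*$ multiplies units of the base by $Q^2$, and $Q^2-1$ is invertible in $\mathbb Z_{(3)}$. So a $[Q]_*$-invariant element is determined by its divisor.

Locally on $Y$, choose a function $\phi$ with divisor $m(-A)-m(0)$. Then $[Q]_*\phi=\phi+u$ for a unit $u$ of the base. The function $(Q^2-1)\phi-u$ is $[Q]_*$-invariant and independent of $\phi$, so it glues. Divide it by $m(Q^2-1)$ to obtain $\theta_A$.

In each asserted identity, the two sides are $[Q]_*$-invariant and have the same divisor. For (3.1), note that $[Q]_*$ commutes with $[c]^*$ and with translation by $A$. ∎

We need $\theta_A$ on the Tate curve. Let $F'=\mathbb Q(\mu_{3m})$ and $\mathcal K=F'((q^{1/(3m)}))$. Put
$$\vartheta(t)=\prod_{n\ge0}(1-q^nt)\prod_{n\ge1}(1-q^n/t).$$

**Lemma 3.2.** *For $A=q^\alpha\xi$ with $\alpha\in\frac1m\mathbb Z$ and $\xi\in\mu_m$, we have, in multiplicative notation,*
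$$\theta_A(t)=q^{(\alpha^2-\alpha)/2}\,t^\alpha\,\vartheta(tA)/\vartheta(t).$$

*Proof.* We have $\vartheta(qt)=-t^{-1}\vartheta(t)$. So the $2m^2$-th power of the right side is an elliptic function that depends only on $A$ modulo $q^{\mathbb Z}$. It has the correct divisor.

The nine preimages of $t$ under $[3]$ are $t'=\zeta^iq^{j/3}t^{1/3}$ with $0\le i,j\le2$. They satisfy $\prod t'=q^3t^3$ and $\prod\vartheta(t'A)=\vartheta(tA^3)$. Since
$$\tfrac92(\alpha^2-\alpha)+3\alpha=\tfrac12\big((3\alpha)^2-3\alpha\big),$$
the right side satisfies the norm relation of Lemma 3.1. ∎

For $u\in\mathcal K^\times\otimes\mathbb Z_{(3)}$, let $v(u)\in\mathbb F_3$ be its valuation modulo $3$, normalized by $v(q^{1/3})=1$. Let $\operatorname{lc}(u)\in F'^\times/3$ be the class of its leading coefficient.

Let $t=q^x\zeta^y\ne1$ with $x\in\{0,\frac13\}$, and choose $\alpha$ with $0\le x+\alpha<1$. Lemma 3.2 gives
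$$v(\theta_A(t))=3x\alpha,\qquad \operatorname{lc}(\theta_A(t))=\alpha y[\zeta]+\mathbf 1_{x=\alpha=0}[1-\zeta^y\xi]-\mathbf 1_{x=0}[1-\zeta^y].\tag{3.2}$$

On $Y(3^nm)$, write the tautological basis as $\tilde e_i=a_i+P_i$, with $a_i$ of order $3^n$ and $P_i$ of order $m$. For $D\neq1$, the Gauss sum formed with the Weil pairing $\langle P_1,P_2\rangle$ is a square root of $D$. It gives a basis $s$ of the sheaf $\mathbb Z_3(\chi)$, and $\gamma^*s=\chi(\det\gamma)s$ for $\gamma\in\mathrm{GL}_2(\mathbb Z/3^nm)$. For $D=1$ put $s=1$. Using Kummer classes, define
$$\tilde z_n=\theta_{P_1}(a_1)\cup\theta_{P_2}(a_2)\cup s\ \in\ H^2\big(Y(3^nm),\mathbb Z/3^n(2)\otimes\chi\big).$$
Take the trace to $Y(3^n)$ and apply the Hochschild–Serre map, which is defined because geometric $H^2$ vanishes. This gives $z_n\in H^1(\mathbb Q,A_n\otimes\chi)$.

**Lemma 3.3.** *The system $z=(z_n)_{n\ge1}$ lies in $\varprojlim\mathcal H_n$.*

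*Proof.* The curve $Y(3^{n+1}m)$ is the fibre product over $Y(3^nm)$ of the coverings $[3]^{-1}(\tilde e_1)$ and $[3]^{-1}(\tilde e_2)$. The sections $s$ are compatible because $\chi(9)=1$. The projection formula and $[3]_*\theta_A=\theta_{3A}$ now show that $\tilde z_{n+1}$ maps to $\tilde z_n$.

It follows that $z_n$ is a corestriction from $\mathbb Q(\mu_{3^r})$ for every $r$. Such a class is unramified at each prime $\ell\ne3$, as in [Ka, Lemma 8.5]. Indeed, $H^1(I_\ell,A_n\otimes\chi)$ is a finite $3$-group, and the residue degrees of $\ell$ in these fields are divisible by arbitrarily large powers of $3$. ∎

## 4. The class generates

**Theorem 4.1.** *For every $n\ge1$, the $\mathrm{GL}_2(\mathbb Z/3^n)$-translates of $z_n$ generate $\mathcal H_n$.*

*Proof.* By Lemmas 2.2 and 3.3 and Nakayama's lemma, we may assume $n=1$.

The residue of a cup product of two Kummer classes is their tame symbol, up to a universal sign. Pull back to the Tate curve at a cusp, and let $(a,b)$ be the value there of $(a_1,a_2)$. Over $\mathcal K$ the covering $Y(3m)\to Y(3)$ splits. The ramification index of $\mathcal K$ over $F((q^{1/3}))$ is $m$, which is prime to $3$. So the image in $F'^\times/3$ of the residue of $z_1$ is, up to sign,
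$$\partial(a,b)=\sum_{(A,B)}\chi(\det(A,B))\Big(v(\theta_A(a))\operatorname{lc}(\theta_B(b))-v(\theta_B(b))\operatorname{lc}(\theta_A(a))\Big).\tag{4.1}$$
Here $(A,B)$ runs over the bases of $E[m]$.

**Case $D=1$.** Here $F'=F$ and $\dim\mathcal H_1=6$. The translates of $z_1$ are classes $z(a,b)$ indexed by bases of $E[3]$. They satisfy $z(-a,b)=z(a,b)=-z(b,a)$. We may therefore write them as $z(l,l')$, for distinct lines $l,l'$ in $\mathbb F_3^2$. Up to sign there are six, and we show that they are independent.

Using $(1-\zeta)^2=-3\zeta$ and $1+\zeta=-\zeta^2$, formula (3.2) gives these values of $(v,\operatorname{lc})$ for $\theta_A(t)$:

| | $A=\pm q^{1/2}$ | $A=-1$ |
|---|---|---|
| $t=q^{1/3}\zeta^y$ | $(\frac12,\ \frac y2[\zeta])$ | $(0,\ 0)$ |
| $t=\zeta$ | $(0,\ -\frac12[3])$ | $(0,\ -\frac12[3])$ |

Summing over the six ordered pairs $A\ne B$ in (4.1), we find
$$\partial(q^{1/3}\zeta^y,q^{1/3}\zeta^{y'})=\tfrac12(y'-y)[\zeta],\qquad \partial(q^{1/3}\zeta^y,\zeta)=-[3].$$

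Suppose that $\sum_{\{l,l'\}}c(l,l')z(l,l')=0$, with $c$ antisymmetric. Given a line $l$, take the cusp at which $l$ becomes $\mu_3$. The other lines become $l_y=\langle q^{1/3}\zeta^y\rangle$ for $y\in\mathbb F_3$. The coefficients of $[\zeta]$ and $[3]$ in the residue give
$$c(l_0,l_1)+c(l_1,l_2)+c(l_2,l_0)=0,\qquad \sum_{l'\ne l}c(l',l)=0.$$
The first equations, for all four $l$, say that $c$ is a cocycle on the tetrahedron whose vertices are the four lines. So $c(l,l')=\varphi(l)-\varphi(l')$ for some function $\varphi$. The second equations then say that $4\varphi(l)=\sum_{l'}\varphi(l')$. Since $4\neq0$ in $\mathbb F_3$, the function $\varphi$ is constant and $c=0$.

**Case $D\ne1$.** Now $\mathcal H_1\cong\mathrm{St}$ is irreducible. It suffices to show that $\partial(q^{1/3},\zeta)\ne0$.

Let $\eta=e^{2\pi i/m}$. Write $A=q^{i/m}\eta^{i'}$ and $B=q^{j/m}\eta^{j'}$, with $-m/3<i<2m/3$ and $0\le j<m$. By (3.2),
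$$\partial(q^{1/3},\zeta)=\sum_{i,i',j,j'}\chi(ij'-i'j)\,\frac im\Big(\frac jm[\zeta]-[1-\zeta]+\mathbf 1_{j=0}[1-\zeta\eta^{j'}]\Big).$$
The first two terms in the bracket contribute zero, as one sees by multiplying $(i',j')$ by a unit on which $\chi$ is $-1$. Hence
$$\partial(q^{1/3},\zeta)=b_\chi\,[u_\chi],\qquad b_\chi=\sum_{-m/3<i<2m/3}\chi(i)\,i,\qquad u_\chi=\prod_{j'\bmod m}(1-\zeta\eta^{j'})^{\chi(j')}.$$

For the first factor, shifting the negative $i$ by $m$ gives
$$b_\chi=\sum_{0<i<m}\chi(i)\,i-m\chi(-1)\sum_{0<i<m/3}\chi(i).$$
The classical class number formulas (see [Be]) evaluate these two sums.

- For $D>0$ they are $0$ and $\frac12h(-3D)$. So $b_\chi=-\frac m2h(-3D)$.
- For $D<0$ they are $-mh'$ and $\frac12(3-\chi(3))h'$, where $h'=h(D)$, except that $h'=\frac12$ for $D=-4$. So $b_\chi=mh'$.

In both cases $3\nmid b_\chi$.

For the second factor, let $\epsilon>1$ be the fundamental unit of the real quadratic subfield of $F(\sqrt D)$. Expanding the logarithm and using $\chi(3)=-1$, we get
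$$\log|u_\chi|=-\operatorname{Re}\Big(\sqrt D\sum_{n\ge1}\frac{\chi(n)\zeta^n}{n}\Big)=\begin{cases}\sqrt D\,L(1,\chi)=2h(D)\log\epsilon,&D>0,\\[2pt] \frac12\sqrt{-3D}\,L(1,\chi_{-3D})=h(-3D)\log\epsilon,&D<0.\end{cases}$$
Thus $u_\chi\overline{u_\chi}$ is a power of $\epsilon$ with exponent prime to $3$. If $u_\chi$ were a cube in $F'$, the abelian field $F'$ would contain the real cube root of $\epsilon$. This is impossible, because that root generates a non-Galois cubic extension of $\mathbb Q(\epsilon)$. So $[u_\chi]\neq0$. ∎

## 5. Proof of Theorem C

Fix an isomorphism $\overline{\mathbb Q}_3\cong\mathbb C$. Let $\Phi/\mathbb Q_3$ be a finite coefficient field with ring of integers $\mathcal O$. We may enlarge it whenever convenient. Put $W=V_f\otimes\chi\cong V_g$. For a stable lattice $T\subset W$, let
$$\Lambda=\mathcal O[[\operatorname{Gal}(\mathbb Q(\mu_{3^\infty})/\mathbb Q)]][\tfrac13],\qquad \mathbf H^i(W)=\Big(\varprojlim_nH^i\big(\mathbb Z[\mu_{3^n},\tfrac1{3D}],T/3^n\big)\Big)[\tfrac13].$$
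The ring $\Lambda$ is a product of two domains. Write $\sigma_b$ for the Galois element with cyclotomic character $b$.

### 5.1. Moments

Fix a power $N'\ge9$ of $3$ that is divisible by $N$. For a primitive vector $\nu\in(\mathbb Z/N')^2$ and $3^n\ge N'$, consider the finite étale surjection
$$\pi_\nu:Y(3^n)\to Y_1(N')\otimes\mathbb Q(\mu_{3^n}),\qquad (E,e_1,e_2)\mapsto\Big(E,\ \tfrac{3^n}{N'}(\nu_1e_1+\nu_2e_2),\ \langle e_1,e_2\rangle\Big).$$
Let $\gamma\in\mathrm{GL}_2(\mathbb Z_3)$ act on the column $(e_1,e_2)^{\mathsf T}$. Then
$$\pi_{\nu*}\circ\gamma^*=\sigma_{\det\gamma}\circ\pi_{\nu\gamma^{-1}*}.\tag{5.1}$$

Let $\mathcal S=\operatorname{Sym}^{k-2}(T_3E(-1))$. On $Y(3^n)$, the sheaf $\mathcal S(-2)/3^n$ has the basis
$$w_j=e_1^{\,j-1}e_2^{\,k-1-j}\otimes\langle e_1,e_2\rangle^{\otimes(-k)},\qquad1\le j\le k-1.$$
Trace to level $N$, followed by projection to $V_f$, maps $H^1(Y_1(N')_{\overline{\mathbb Q}},\mathcal S)\otimes\mathcal O$ onto a lattice $T_f\subset V_f$. Take $T=T_f\otimes\chi$.

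For $x=(x_n)\in\varprojlim\mathcal H_n$, the classes $\pi_{\nu*}(x_n\cup w_j)$ are compatible in $n$. Their images define an element
$$y_{\nu,j}(x)\in\mathbf H^1(W).$$
This is the construction of [Ka, §8.4]. For $\tau=\operatorname{diag}(t_1,t_2)$ we have $\tau^*w_j=t_1^{j-1-k}t_2^{-j-1}w_j$. So (5.1) gives
$$y_{\nu,j}(\tau^*x)=t_1^{k+1-j}\,t_2^{j+1}\,\sigma_{t_1t_2}\,y_{\nu\tau^{-1},j}(x).\tag{5.2}$$

**Proposition 5.1.** *We have $T_f/3^n\in\mathcal C$ for all $n$, and $\mathbf H^2(W)=0$. The finitely many elements $y_{\nu,j}(z)$ generate $\mathbf H^1(W)$ over $\Lambda$.*

*Proof.* Trace along $\pi_\nu$ is surjective on geometric $H^1$, because the curves are affine. So the maps $x\mapsto\pi_{\nu*}(x\cup w_j)$ combine to a Galois-equivariant surjection
$$(A_n\otimes\mathcal O)^{k-1}\longrightarrow\operatorname{Ind}_{\mathbb Q(\mu_{3^n})}^{\mathbb Q}(T_f/3^n).$$
The source lies in $\mathcal C$. Hence $T_f/3^n\in\mathcal C$, and $\mathbf H^2(W)=0$ by Lemma 2.1. The same lemma gives a surjection
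$$(\mathcal H_n\otimes\mathcal O)^{k-1}\longrightarrow H^1\big(\mathbb Z[\mu_{3^n},\tfrac1{3D}],T/3^n\big).$$

By Theorem 4.1, the target is spanned by the images of the classes
$$\pi_{\nu*}(\gamma^*z_n\cup w_j)=\sigma_{\det\gamma}\,\pi_{\nu\gamma^{-1}*}\big(z_n\cup(\gamma^{-1})^*w_j\big).$$
Each $(\gamma^{-1})^*w_j$ is a linear combination of $w_1,\dots,w_{k-1}$. So the moments of $z$ generate every finite layer over the integral Iwasawa algebra. By compactness they generate the limit. ∎

### 5.2. Kato's theorems

Let $1\le r\le k-1$, and let $\psi$ be a Dirichlet character of $3$-power conductor. Define a functional $\mathcal E_{r,\psi}:\mathbf H^1(W)\to\overline{\mathbb Q}_3$ as follows. Twist to $W(k-r)$ and project to a layer $\mathbb Q(\mu_{3^n})$ through which $\psi$ factors. Apply the dual exponential $\exp^*$ at $3$, then apply $\sum_b\psi(b)\sigma_b$, and take the coefficient of $g$. For $\lambda\in\Lambda$,
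$$\mathcal E_{r,\psi}(\lambda x)=\lambda(r,\psi)\,\mathcal E_{r,\psi}(x),\qquad\text{where }\ \sigma_b(r,\psi)=b^{r-k}\psi(b)^{-1}.$$

Fix an integer $c>1$ with $c\equiv1\pmod{6mN'}$. Put
$$\mu_j=(c^2-c^{k+1-j}\sigma_c)(c^2-c^{j+1}\sigma_c).$$
This is not a zero divisor in $\Lambda$, because $\sigma_c$ has infinite order.

Let $M=m$; when $D=1$ we also allow $M=1$. The classes ${}_c\theta(\tilde e_1)\cup{}_c\theta(\tilde e_2)\cup s$ on $Y(3^nM)$ define an element $\kappa^M\in\varprojlim\mathcal H_n$, exactly as in §3. By the definitions in [Ka, §§2.2, 5.1, 8.4, 8.9], the class $y_{\nu,j}(\kappa^M)$ is the $\chi$-component of Kato's system
$$\big({}_{c,c}z^{(3)}_{3^n|D|}(f,k,j,\alpha,S)\big)_n .$$
Here $S$ is the set of primes dividing $3M$, and $\alpha\in\mathrm{SL}_2(\mathbb Z)$ satisfies $(0,1)\alpha^{-1}\equiv\nu\pmod{N'}$. The $\chi$-component is obtained by identifying $V_f$ with $W$ over $\mathbb Q(\mu_{3^n|D|})$ and corestricting to $\mathbb Q(\mu_{3^n})$.

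We use three results of Kato. None needs ordinarity or residual irreducibility. A subscript on $L$ lists the omitted Euler factors.

**(K1)** [Ka, Thm. 12.4(2)]. The $\Lambda$-module $\mathbf H^1(W)$ is free of rank one.

**(K2)** [Ka, Thm. 12.5(1)], applied to $g$. The module of zeta elements has a generator $\mathbf z\in\mathbf H^1(W)$ such that, for suitable nonzero periods $\Omega^\pm$,
$$\mathcal E_{r,\psi}(\mathbf z)=(2\pi i)^{k-1-r}L_{\{3\}}(g,\psi,r)/\Omega^\pm,\qquad\pm=(-1)^{k-1-r}\psi(-1).$$

**(K3)** [Ka, Thms. 6.6(1) and 9.7], applied to $f$ with $r=k-1$ and the character $\chi\psi$. We have
$$\mathcal E_{k-1,\psi}\big(y_{\nu,j}(\kappa^M)\big)=C\cdot\mu_j(k-1,\psi)\cdot L_S(f,\chi\psi,k-1).$$
The constant $C$ is a modular symbol divided by a period. It may be zero, and it depends on $\psi$ only through $\psi(-1)$.

The next lemma follows the argument of [Ka, §§13.9–13.10].

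**Lemma 5.2.** *We have $y_{\nu,j}(\kappa^M)\in\mu_j\Lambda\mathbf z$.*

*Proof.* We have $L_S(f,\chi\psi,k-1)=P(k-1,\psi)\,L_{\{3\}}(g,\psi,k-1)$. Here $P=1$, unless $M=2$, in which case
$$P=1-a_2(f)2^{-k}\sigma_2^{-1}+2^{-k-1}\sigma_2^{-2}.$$
By (K2) and (K3), there is $C'\in\Lambda$, constant on each of the two components, such that $y_{\nu,j}(\kappa^M)-C'P\mu_j\mathbf z$ is killed by every $\mathcal E_{k-1,\psi}$.

For all but finitely many $\psi$ we have $L_{\{3\}}(g,\psi,k-1)\ne0$. This follows from absolute convergence if $k\ge4$, and from Rohrlich's theorem [Ka, Thm. 13.5] if $k=2$. For these $\psi$, the functional $\mathcal E_{k-1,\psi}$ is nonzero by (K2). An element of $\Lambda$ with infinitely many zeros on each component vanishes. By (K1), the difference above is therefore zero. ∎

### 5.3. Comparison

Let $\delta_1=\operatorname{diag}(c,1)$ and $\delta_2=\operatorname{diag}(1,c)$. Put $z'=(c^2-\delta_1^*)(c^2-\delta_2^*)z$. Since $\delta_i\equiv1\pmod{N'}$, formula (5.2) gives
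$$y_{\nu,j}(z')=\mu_j\,y_{\nu,j}(z).\tag{5.3}$$
By (3.1), the system $z'$ comes from the traces of
$$\big({}_c\theta(\tilde e_1)-{}_c\theta(a_1)\big)\cup\big({}_c\theta(\tilde e_2)-{}_c\theta(a_2)\big)\cup s.$$
Expand this into four terms. The first gives $\kappa^m$.

Suppose $D\ne1$. Each other term contains some ${}_c\theta(a_i)$. It is negated by the deck transformation that multiplies $P_i$ by a unit on which $\chi$ is $-1$. So its trace vanishes, and $z'=\kappa^m$.

Suppose $D=1$. The sections $a_i=\frac12e_i$ are defined on $Y(3^n)$. By $[2]_*$-invariance, the norm of ${}_c\theta(a_i+P_i)$ to $Y(3^n)$ is $2\,{}_c\theta(2a_i)-2\,{}_c\theta(a_i)$. By the projection formula, $z'-\kappa^2$ is an integral combination of translates of $\kappa^1$ by diagonal matrices.

In both cases, (5.2) and Lemma 5.2 give $y_{\nu,j}(z')\in\mu_j\Lambda\mathbf z$. By (5.3) and (K1) we can cancel $\mu_j$, so $y_{\nu,j}(z)\in\Lambda\mathbf z$. Proposition 5.1 now gives $\mathbf H^1(W)=\Lambda\mathbf z$ and $\mathbf H^2(W)=0$. This proves Theorem C. ∎

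## 6. Proof of Theorems A and B

Put $V=W(k/2)$.

**Proposition 6.1.** *The dimension of $\operatorname{Sel}(V)$ is $0$ if $L(g,k/2)\ne0$, and $1$ if $L(g,k/2)=0$.*

*Proof.* By Lemma 2.1 and Proposition 5.1, we have $H^2(G_\Sigma,V)=0$, and the specialization map $\mathbf H^1(W)\to H^1(G_\Sigma,V)$ is onto. Since $V$ is irreducible and odd, the global Euler characteristic formula shows that $H^1(G_\Sigma,V)$ is a line. By Theorem C, the image of $\mathbf z$ spans it.

For $\ell\mid D$ we have $H^1(\mathbb Q_\ell,V)=0$, because inertia acts through the nontrivial character $\chi$. So $\operatorname{Sel}(V)$ is cut out of this line by the condition at $3$.

The Frobenius eigenvalues on $D_{\rm cris}(V)$, if there are any, have complex absolute value $3^{-1/2}$ or $3^{-1}$. This follows from Deligne's bound and local–global compatibility [Sa]. In particular, none equals $1$. Hence the Euler factor at $3$ is nonzero at the centre. Since $V\cong V^*(1)$, it also follows from [BK, §3] that
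$$\ker(\exp^*)=H^1_{\rm g}(\mathbb Q_3,V)=H^1_{\rm f}(\mathbb Q_3,V).$$
Thus the line is Selmer exactly when $\mathcal E_{k/2,1}(\mathbf z)=0$. By (K2), this means $L(g,k/2)=0$. ∎

If $\varepsilon(g)=-1$, then $L(g,k/2)=0$, and Theorem B(2) follows. For Theorem B(1) it remains to prove the following.

**Proposition 6.2.** *If $\varepsilon(g)=+1$, then $\dim\operatorname{Sel}(V)$ is even.*

This can also be deduced from the relative parity theorem in the preprint [BKNO]. We give a proof from published results.

We use the formula of Mazur and Rubin [MR, Thm. 1.4], combined with Flach's pairing [Fl]; see [Ne] for this form. Let $T_1,T_2$ be lattices in irreducible two-dimensional geometric representations $V_1,V_2$, with perfect equivariant alternating pairings to $\mathcal O(1)$. Suppose their reductions are identified with a single module $\overline T$, compatibly with the pairings. Let $\mathcal F_{i,\ell}$ be the image of $H^1_{\rm f}(\mathbb Q_\ell,T_i)$ in $H^1(\mathbb Q_\ell,\overline T)$. Then
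$$\dim\operatorname{Sel}(V_1)-\dim\operatorname{Sel}(V_2)\equiv\sum_\ell\dim\frac{\mathcal F_{1,\ell}}{\mathcal F_{1,\ell}\cap\mathcal F_{2,\ell}}\pmod2.\tag{6.1}$$

*Proof.* Let $E_0$ be an elliptic curve of conductor $27$. Put $V_1=V_f(k/2)$ and $V_2=V_3E_0\otimes\Phi$, and let $\mathbb F$ be the residue field of $\mathcal O$. Both representations are irreducible, unramified outside $3$, and have cyclotomic determinant. By Proposition 5.1, applied to $f$ and to the newform of $E_0$, both have residual constituents $\mathbb F$ and $\mathbb F(1)$.

By Ribet's lemma [Ri, Prop. 2.1], there are lattices $T_i\subset V_i$ whose reductions are nonsplit extensions
$$0\to\mathbb F(1)\to\overline T_i\to\mathbb F\to0.$$
The extension classes lie in $\mathbb Z[\frac13]^\times\otimes\mathbb F$, which has dimension one. So $\overline T_1\cong\overline T_2$. Fix an isomorphism, and rescale one determinant pairing by a unit so that it is symplectic.

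For a quadratic or trivial character $\chi'$ unramified at $3$, put $s_i(\chi')=\dim\operatorname{Sel}(V_i\otimes\chi')$. Apply (6.1) to the lattices $T_i\otimes\chi'$. The terms with $\ell\ne3$ vanish. Indeed, if $\chi'$ is unramified at $\ell$, both local conditions are the unramified one. If it is ramified, the local $H^1$ is zero. Therefore $s_1(\chi')-s_2(\chi')\bmod2$ depends only on $\chi'(3)$.

By the parity theorem for elliptic curves over $\mathbb Q$ [DD, Thm. 1.4],
$$(-1)^{s_2(\chi')}=\varepsilon(E_0\otimes\chi')=\varepsilon(E_0)\chi'(-27).$$
So $s_1(\chi')\bmod 2$ depends only on $\chi'(3)$ and $\chi'(-1)$.

Since $\varepsilon(f\otimes\chi)=+1$, the theorem of Waldspurger and Friedberg–Hoffstein [FH, Thm. B] gives a quadratic character $\chi'$ that agrees with $\chi$ locally at $3$ and $\infty$ and satisfies $L(f\otimes\chi',k/2)\ne0$. By [Ka, Thm. 14.2], this nonvanishing implies $s_1(\chi')=0$. Hence $s_1(\chi)=\dim\operatorname{Sel}(V)$ is even. ∎

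Propositions 6.1 and 6.2 prove Theorem B. Theorem A is the case $N=D=1$. ∎

## 7. Proof of Corollary D

For $f$ of level one, $\varepsilon(f\otimes\chi_D)=(-1)^{k/2}\operatorname{sgn}D$.

(1) Let $\sum c(n)q^n$ be an eigenform in Kohnen's space, corresponding to $f\in S_{2\lambda}(\mathrm{SL}_2(\mathbb Z))$. By [KZ, Thm. 1], $|c(|D|)|^2$ is a nonzero multiple of $L(f\otimes\chi_D,\lambda)$. So $c(|D|)\neq0$ by Theorem B. The correspondence matches eigenbases of the two spaces, and the $D$-th Shimura map sends this eigenform to $c(|D|)f$ [Ko1]. So that map is an isomorphism.

(2) By Theorem B, it suffices to show that regular discriminants have lower density at least $1/4$ among the fundamental discriminants of each sign.

The classes $D\equiv2\pmod3$ and $D\equiv3\pmod9$ have relative densities $3/8$ and $1/8$. For $D$ in either class, $\mathbb Q(\sqrt{-3},\sqrt D)$ has one prime above $3$.

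For negative $D$ in either class, the mean size of the $3$-torsion of the class group is $2$. This is the Davenport–Heilbronn theorem, as refined in [NH]. So at least half of these $D$ satisfy $3\nmid h(D)$. For them, Scholz's reflection theorem shows that $\mathbb Q(\sqrt{-3D})$ also has class number prime to $3$. The $3$-class group of the biquadratic field is the product of those of its quadratic subfields, so these $D$ are regular.

Finally, passing from $D$ to the discriminant of $\mathbb Q(\sqrt{-3D})$ changes the sign, exchanges the two classes and preserves regularity. This gives the same bound for positive $D$. ∎
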